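\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,esint,geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Conjecture}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Iso}{Iso}
\newcommand{\B}{\mathbb{B}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\begin{center}
\Large On the thin part of manifolds of negative Ricci curvature
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove non-collapsing theorems of Kazhdan--Margulis type under negative Ricci curvature. Results of this kind were available for locally symmetric spaces, under a sign condition on the sectional curvature, or with constants depending on the diameter. Given $n\geq 2$ and $\lambda\in(0,1]$, the following hold with no bound on the diameter.
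\begin{itemize}
\item Every complete $n$-manifold with $\sec\geq-1$ and $\Ric\leq-\lambda$ has a point of injectivity radius at least $\varepsilon(n,\lambda)$. If its volume is finite, the points of injectivity radius below $\varepsilon$ make up a fraction at most $C\varepsilon^a$ of it.
\item Complete $n$-manifolds with $-(n-1)\leq\Ric\leq-\lambda$ whose unit balls have non-collapsed universal covers obey a uniform lower volume bound, and so do their quotients by discrete groups of isometries.
\item For closed manifolds in either class, the order of the isometry group is at most a constant times the volume.
\item For $n\geq3$, the volume of an Einstein $n$-manifold with $\Ric=-(n-1)$ is bounded below in terms of the average of $|\Rm|^{n/2}$.
\end{itemize}
The proofs combine limits of discrete groups and gaps in their spectra of norms, as used by Santos-Rodr\'iguez--Zamora, with the Bochner formula and the codimension four theorem of Cheeger--Naber.
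\end{abstract}

\section{Introduction}

Let $M$ be a complete Riemannian $n$-manifold and $\Gamma\leq\Iso(M)$ a discrete group, which may be trivial and may have torsion. The $\varepsilon$\textit{-thin part} of $X=M/\Gamma$ is
\[ X_{<\varepsilon}:=\{x\in X\mid \vol B_x(1,X)<\varepsilon\}. \]
Kazhdan and Margulis showed that if $M$ is a symmetric space of non-compact type, then $X$ cannot be thin everywhere \cite{KM}. It is natural to ask whether negative Ricci curvature is what makes this true. Collapse produces local symmetries \cite{CFG}, and by Bochner's theorem negative Ricci curvature rules out global ones.

Rong turned this observation into lower volume bounds for manifolds of bounded curvature and bounded diameter \cite{Rong}. With bounded diameter the local symmetries have a single type, and the volume of their orbits is a function to which the maximum principle applies. Without it, the symmetries change from one region to the next and there is no such function. To our knowledge it has been an open problem whether the diameter bound can be removed, even for Einstein manifolds of bounded curvature in dimensions $n\geq5$. We show that it can.

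Our strategy comes from the work of Santos-Rodr\'iguez--Zamora on fundamental groups of $RCD$ spaces \cite{SZ}, which builds on \cite{KW}. They replace a discrete group by its limit, show that on a non-collapsed cover no small subgroup is lost in doing so, and use gaps in the spectrum of norms to find subgroups that do not depend on the base point. We apply this to the shortest local deck transformations of $X$. After rescaling they converge to a lattice of commuting Killing fields, and the gaps select sublattices whose covolumes can be glued into a strictly subharmonic function on the thin part.

Throughout, $n\geq2$ and $\lambda\in(0,1]$.

\subsection{Lower sectional curvature bounds}

\begin{thm}\label{sec-thm}
Let $X=M/\Gamma$, where $M$ satisfies $\sec\geq-1$ and $\Ric\leq-\lambda$.
\begin{enumerate}
\item There is $x\in X$ with $\vol B_x(1,X)\geq\varepsilon(n,\lambda)>0$.
\item If $X$ has finite volume, then for all $\varepsilon>0$,
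\[ \vol(X_{<\varepsilon})\leq C(n,\lambda)\,\varepsilon^{c(n)\lambda}\,\vol(X). \]
\end{enumerate}
\end{thm}

The hypotheses force $\sec\leq n-2$. When $X$ is a manifold, its injectivity radius at $x$ is therefore at least $c(n)\vol B_x(1,X)$ \cite{CGT}, and both statements hold with the injectivity radius in place of the volume of unit balls. The product of a hyperbolic surface with a short circle shows that $\lambda=0$ cannot be allowed.

\subsection{Non-collapsed covers and isometry groups}

We say that $M$ has $v$\textit{-non-collapsed local covers} if for each $x\in M$, the unit ball around a lift of $x$ in the universal cover of $B_x(1,M)$ has volume at least $v$. This holds if all unit balls of $M$, or of its universal cover, have volume at least $v$. See \cite{HKRX} for the study of collapse under this condition. It gives no bound on the sectional curvature.

\begin{thm}\label{ric-thm}
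For all $v,\eta>0$ there is $\varepsilon(n,\lambda,v,\eta)>0$ with the following property. If $M$ satisfies $-(n-1)\leq\Ric\leq-\lambda$ and has $v$-non-collapsed local covers, and $X=M/\Gamma$ has finite volume, then
\[ \vol(X_{<\varepsilon})\leq\eta\vol(X). \]
In particular, $\vol(X)\geq\varepsilon(n,\lambda,v)>0$.
\end{thm}

This gives a bound of Hurwitz type.

\begin{cor}\label{hurwitz}
If $M$ is closed and satisfies the hypotheses of Theorem \ref{ric-thm}, then $|\Iso(M)|\leq C(n,\lambda,v)\vol(M)$. Under the hypotheses of Theorem \ref{sec-thm}, the same holds with a constant $C(n,\lambda)$.
\end{cor}

\subsection{Einstein manifolds}

For Einstein metrics an integral curvature bound suffices.

\begin{thm}\label{einstein}
For all $n\geq3$ and $E,\eta>0$ there is $\varepsilon(n,E,\eta)>0$ with the following property. If $M$ satisfies $\Ric=-(n-1)$, the quotient $X=M/\Gamma$ has finite volume, and $\fint_X|\Rm|^{n/2}\leq E$, then $\vol(X_{<\varepsilon})\leq\eta\vol(X)$. In particular, $\vol(X)\geq\varepsilon(n,E)>0$.
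\end{thm}

\subsection{Previously known results}

For symmetric spaces, Gelander showed that the thin part occupies a uniformly small fraction of the volume \cite{Gel}, and Gelander--Levit--Margulis obtained a power rate \cite{GLM}.

\begin{thm}
(Kazhdan--Margulis, Gelander--Levit--Margulis) Let $M$ be a symmetric space of non-compact type. There are $\varepsilon_0,a,C>0$ such that no quotient $X=M/\Gamma$ is $\varepsilon_0$-thin everywhere, and $\vol(X_{<\varepsilon})\leq C\varepsilon^a\vol(X)$ whenever $\Gamma$ is a lattice.
\end{thm}

Theorem \ref{sec-thm} contains this statement, and its proof uses no structure theory of semisimple groups. In variable curvature one has the following \cite{Gro,Hei}.

\begin{thm}
(Margulis, Heintze) A closed $n$-manifold with $-1\leq\sec<0$ has a point of injectivity radius at least $\varepsilon(n)$.
\end{thm}

This was extended to $-1\leq\sec\leq0$ and $\Ric<0$ by means of local splitting structures \cite{Buy,CCR}. Those results need no uniform $\lambda$, but they depend on the sign of the sectional curvature. With no such sign condition, the closest result is that of Rong \cite{Rong} mentioned above. For Einstein four-manifolds, Cheeger--Tian proved non-collapsing theorems that rely on the Chern--Gauss--Bonnet formula \cite{CT}. Negative Einstein manifolds with cocompact symmetry are studied by B\"ohm--Lafuente \cite{BL}.

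Katsuda \cite{Kat} and Dai--Shen--Wei \cite{DSW} made Bochner's finiteness theorem quantitative; see also \cite{vL}.

\begin{thm}
(Dai--Shen--Wei) If $M$ is closed and $-(n-1)\leq\Ric\leq-\lambda$, then $|\Iso(M)|$ is bounded in terms of $n$, $\lambda$, an upper bound on the volume, and a lower bound on the injectivity radius.
\end{thm}

Corollary \ref{hurwitz} replaces the injectivity radius by the volume of local covers, and makes the bound linear in the volume.

\subsection{Open problems}

Our method needs most of $X$ to be smooth at a definite scale after passing to local covers. It does not settle the following well known problem.

\begin{con}
Closed Einstein $n$-manifolds with $\Ric=-(n-1)$ have volume at least $\varepsilon(n)>0$.
\end{con}

We also do not know whether Theorem \ref{ric-thm} holds with a power rate. The constants below are obtained by compactness and are not explicit.

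\subsection{Overview}

Section \ref{preamble} sets up charts and their local groups, and proves a Bochner inequality for commuting Killing fields. In Section \ref{local} we pass to the limit of the local groups and attach an almost subharmonic function to each thin chart (Theorem \ref{potentials}). In Section \ref{global} we glue these functions, deduce a linear isoperimetric inequality for the thin part, and bound its volume (Theorem \ref{main}). Theorem \ref{sec-thm} is proved in Section \ref{thick}, and the remaining results in Section \ref{singular}.

\section{Preamble}\label{preamble}

\subsection{Notation}

From now on $M$ is a complete connected smooth $n$-manifold with
\[ -(n-1)\leq\Ric\leq-\lambda, \]
and $\pi:M\to X=M/\Gamma$ is the projection. Functions on $X$ are identified with $\Gamma$-invariant functions on $M$, and are integrated over a fundamental domain. We write $B_x(r,X)$ for metric balls and $\B_r$ for the ball of radius $r$ around $0\in\mathbb{R}^n$. The letters $C,c$ denote positive constants that depend only on $n$ and may change from line to line. Any other dependence is displayed.

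\subsection{Regular points}

Fix $\kappa=\kappa(n)>0$, small enough for the estimates of Section \ref{groups}.

\begin{defn}
A \textit{chart} at $x\in M$ is a local diffeomorphism $\iota:\B_{100}\to M$ with $\iota(0)=x$, such that the coordinate functions are harmonic for the pulled back metric $g$, and
\[ |g-g_{\mathbb{R}^n}|+|\partial g|\leq\kappa. \]
The point $x$ is $r$\textit{-regular} if the rescaled manifold $r^{-1}M$ has a chart at $x$. We denote by $\Sigma_r\subset X$ the image of the set of points that are not $r$-regular.
\end{defn}

Charts need not be injective; they are the weak harmonic coordinates of \cite{PWY}. By Arzel\`a--Ascoli, $\Sigma_r$ is open. Restricting and translating charts shows that $\Sigma_r$ increases with $r$, and that every point within distance $20$ of a $2$-regular point is $1$-regular.

In a chart, $\Delta=g^{ij}\partial_i\partial_j$ and $\Delta g_{ij}=-2\Ric_{ij}+Q(g,\partial g)$ with $Q$ quadratic in $\partial g$. Chart metrics with $|\Ric|\leq n-1$ are therefore bounded in $W^{2,p}(\B_{60})$ for each $p<\infty$, and their closure $\mathcal{M}$ in $C^1(\overline{\B}_{50})$ is compact. The elements of $\mathcal{M}$ lie in $W^{2,p}$ and have harmonic coordinates. The bound $\Ric\leq-\lambda$ passes to limits almost everywhere, because $\Ric$ is linear in $\partial^2g$.

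We use three sources of regular points. The first is \cite{JK}, applied to the metric pulled back by the exponential map.

\begin{thm}\label{jk}
(Jost--Karcher) If $|\sec|\leq s^{-2}$ on $B_x(s,M)$, then $x$ is $cs$-regular.
\end{thm}

The second is the estimate of \cite{CN} for the harmonic radius. It is local, so completeness is not required.

\begin{thm}\label{cn}
(Cheeger--Naber) Let $Y$ be an $n$-manifold with $|\Ric|\leq n-1$, and let $y\in Y$. Assume the closed balls around $y$ of radius less than $1$ are compact, and $\vol B_y(1,Y)\geq v$. Then for $r\leq1$, the points of $B_y(1/10,Y)$ that are not $r$-regular have total volume at most $C(n,v)r^3$.
\end{thm}

The third is the $\varepsilon$-regularity theorem of \cite{And}, which is recalled in \cite{CT}. It needs no lower volume bound.

\begin{thm}\label{anderson}
(Anderson) Let $n\geq3$, $\Ric=-(n-1)$ and $s\leq1$. If $s^n\fint_{B_x(s,M)}|\Rm|^{n/2}\leq c$, then $|\Rm|\leq Cs^{-2}$ on $B_x(s/2,M)$.
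\end{thm}

\subsection{Local groups}\label{groups}

Let $\iota,\iota'$ be charts, and suppose $\iota'(z')=\gamma\iota(z)$ with $z,z'\in\B_5$ and $\gamma\in\Gamma$. Lifting through $\iota'$ the images of the segments issuing from $z$, we get a unique smooth map
\[ \tau:\B_{20}\to\B_{100},\qquad \tau(z)=z',\qquad \iota'\circ\tau=\gamma\circ\iota. \]
It is a local isometry between the chart metrics, and it determines $\gamma$. The transformation rule for Christoffel symbols gives $|\partial^2\tau|\leq C\kappa$, so $\tau$ is $C\kappa$-close in $C^2$ to a Euclidean isometry. We call $\tau$ a \textit{transition} if $|\tau(0)|\leq3$.

A composition of transitions and their inverses that is defined near $0$ and moves $0$ by at most $3$ extends uniquely to a transition, which we denote by the same symbol. By uniqueness of lifts, the extension agrees with the composition on every connected neighborhood of $0$ where both are defined.

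Let $G(\iota)$ be the finite set of transitions from $\iota$ to itself, and $N(\iota)$ its cardinality. Let $\mathcal{T}(\iota,\iota')$ be the set of transitions from $\iota$ to $\iota'$ with $\tau(\B_1)\cap\B_1\neq\emptyset$. For an $\mathbb{R}^n$-valued map $V$, let $\|V\|$ be its norm in $L^2(\B_1)$ with respect to Lebesgue measure. For $h\in G(\iota)$ we abbreviate $\|h\|:=\|h-\id\|$, and we set
\[ t(\iota):=\min\big(\{1\}\cup\{\|h\|\mid h\in G(\iota),\ h\neq\id\}\big)>0. \]

\begin{lem}\label{displacement}
Let $z_0=0$ and $z_j=e_j/2$ for $1\leq j\leq n$. For each $h\in G(\iota)$, the components of $h-\id$ are harmonic, and
\[ \|h-\id\|_{C^{2,1/2}(\overline{\B}_9)}\leq C\max_j|h(z_j)-z_j|\leq C_0\|h\|,\qquad C_0=C_0(n). \]
\end{lem}

\begin{proof}
The components of $h$ are harmonic because $h$ is a local isometry. Let $d$ be the length metric of $g$. Minimizing geodesics between points of $\B_{20}$ have Euclidean acceleration $O(\kappa)$, so their velocities are $C\kappa$-close to the direction of the chord. By the first variation formula, $y\mapsto d(z_j,y)^2-|y-z_j|^2$ is $C\kappa$-Lipschitz on $\B_{20}$. Since $|y|^2-|y-z_j|^2=y^j-1/4$ for $j\geq1$, the map
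\[ \Psi(y):=\big(d(z_0,y)^2-d(z_j,y)^2\big)_{j=1}^n \]
differs from the identity by a $C\kappa$-Lipschitz map. Hence $|y-y'|\leq2|\Psi(y)-\Psi(y')|$ on $\B_{20}$.

Put $\mu=\max_j|h(z_j)-z_j|$. As geodesics are nearly straight and $h$ is nearly rigid, $h$ preserves $d$ on $\B_{10}$. So for $y\in\B_{10}$ we have $|d(z_j,h(y))-d(z_j,y)|\leq2\mu$, and therefore $|h(y)-y|\leq C\mu$. The interior Schauder estimate gives the first inequality. In particular $h-\id$ is $C\mu$-Lipschitz, which gives the second.
\end{proof}

For a function $u$ supported in $\B_{5/4}$, define a function on $X$ by
\[ P_\iota u(x):=\sum_{(\gamma,z)\in\Gamma\times\B_{5/4}\,:\,\iota(z)=\gamma x}u(z). \]
Any two pairs in this sum are related by an element of $G(\iota)$, so it has at most $N(\iota)$ terms. The operator $P_\iota$ commutes with $\Delta$ on compactly supported functions, and
\[ \int_Xf\,P_\iota u=\int(f\circ\iota)\,u\,d\vol_g. \]
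If $u$ is supported in $\B_1$, then $(P_{\iota'}u)\circ\iota=\sum_{\tau\in\mathcal{T}(\iota,\iota')}u\circ\tau$ on $\B_1$.

\begin{lem}\label{counting}
Let $\iota,\iota'$ be charts.
\begin{enumerate}
\item[(a)] $|\mathcal{T}(\iota,\iota')|\leq CN(\iota')$, and at least $cN(\iota)$ elements $h\in G(\iota)$ satisfy $|h(0)|\leq1/3$.
\item[(b)] If $x\in\pi\iota(\B_1)$, then $\vol B_x(1,X)\geq c/N(\iota)\geq c\,t(\iota)^{n(n+1)}$.
\item[(c)] If $\tau\in\mathcal{T}(\iota,\iota')$ and $h\in G(\iota)$ has $\|h\|\leq c$, then $\tau h\tau^{-1}\in G(\iota')$ and $\|\tau h\tau^{-1}\|\leq C\|h\|$. In particular, $t(\iota')\leq Ct(\iota)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Partition $\overline{\B}_3$ into $C$ sets of diameter at most $1/4$. Sort $\mathcal{T}(\iota,\iota')$ by the set containing $\tau^{-1}(0)$. If $\tau_0$ is in a given class, then $\tau\mapsto\tau\tau_0^{-1}$ injects that class into $G(\iota')$. For the second assertion, sort $G(\iota)$ by the set containing $h(0)$, and apply $h\mapsto h_0^{-1}h$ to the largest class.

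(b) Let $x=\pi\iota(z)$, and let $u$ be the indicator function of $z+\B_{1/4}$. Then $P_\iota u$ is at most $N(\iota)$, vanishes outside $B_x(1,X)$, and has integral at least $c$. This proves the first inequality. If $h,k\in G(\iota)$ satisfy $|h(z_j)-k(z_j)|\leq c\,t(\iota)$ for all $j$, then $\|k^{-1}h\|<t(\iota)$ by Lemma \ref{displacement}, so $h=k$. The second inequality follows by packing in $(\B_4)^{n+1}$.

(c) We have $\tau^{-1}(\B_1)\subset\B_4$, and $|\tau h(z)-\tau(z)|\leq C\|h\|$ on $\B_4$ by Lemma \ref{displacement}.
\end{proof}

\subsection{Commuting Killing fields}

Let $\mathcal{V}$ be the cone of vector fields on $\overline{\B}_9$ with $\|V\|_{C^{2,1/2}(\overline{\B}_9)}\leq C_0\|V\|$. With the $C^2$ metric, it is a proper metric space.

\begin{defn}
For $g\in\mathcal{M}$, a linear space $\mathfrak{a}\subset\mathcal{V}$ is $g$\textit{-abelian} if it consists of pairwise commuting Killing fields of $g$ with harmonic components. If $A\neq0$ is a lattice in a finite dimensional $g$-abelian space, with basis $V_1,\dots,V_k$, we set
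\[ \phi_A:=\log|V_1\wedge\dots\wedge V_k|_g, \]
and we write $\covol A$ for the covolume of $A$ in its span with respect to $\|\cdot\|$. Neither depends on the basis.
\end{defn}

The pointwise inequality in the next proof is the form of Bochner's formula that underlies \cite{Rong}. We need it across the zeros of $V_1\wedge\dots\wedge V_k$, with uniform bounds.

\begin{prop}\label{bochner}
Let $g\in\mathcal{M}$ satisfy $\Ric\leq-\lambda$, and let $A$ be a lattice of rank $k\geq1$ in a $g$-abelian space. Then $k\leq n$, and with $q=1+1/n$,
\[ \|\phi_A-\log\covol A\|_{L^q(\B_4)}\leq C. \]
Moreover, $\int\phi_A\,\Delta\psi\,d\vol_g\geq k\lambda\int\psi\,d\vol_g$ for all non-negative $\psi\in C^2_c(\B_1)$.
\end{prop}

\begin{proof}
Let $V_1,\dots,V_k$ be a $\|\cdot\|$-orthonormal basis of the span of $A$. Set $w=|V_1\wedge\dots\wedge V_k|_g$ and $\phi=\log w$, so that $\phi=\phi_A-\log\covol A$.

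\textbf{Step 1:} $w$ does not vanish identically on any ball. Otherwise, after shrinking the ball and reordering, there is $j<k$ such that $V_1,\dots,V_j$ are pointwise independent there and $V_k=\sum_{a\leq j}f_aV_a$. Since the fields commute, $V_bf_a=0$ for $a,b\leq j$. The Killing equation for $V_k$, evaluated on a pair $(Y,V_b)$, then gives $\sum_aY(f_a)\langle V_a,V_b\rangle=0$ for all $Y$. So the $f_a$ are constant. The components of $V_k-\sum f_aV_a$ are harmonic for a Lipschitz metric and vanish on a ball, so they vanish identically \cite{AKS}. This contradicts linear independence.

It follows that $k\leq n$. Since $\mathcal{M}$ and the unit sphere of $\mathcal{V}$ are compact, and Step 1 applies to limits, we also get
\begin{equation}\label{wbounds}
\sup_{\B_1}w\geq c,\qquad\sup_{\B_9}w\leq C.
\end{equation}

\textbf{Step 2:} $\Delta\phi\geq k\lambda$ almost everywhere on $\{w>0\}$. The matrix $H_{ab}=\langle V_a,V_b\rangle$ lies in $W^{2,p}$, and the Bochner formula holds almost everywhere. A constant change of basis adds a constant to $\phi=\frac12\log\det H$, so we may compute at a point where $H$ is the identity. There
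\[ \Delta\phi=\sum_a\big(|\nabla V_a|^2-\Ric(V_a,V_a)\big)-\frac12\sum_{a,b}|\nabla H_{ab}|^2. \]
For commuting Killing fields, $\nabla H_{ab}=-2\nabla_{V_b}V_a$. This vector is orthogonal to each $V_e$, because $V_eH_{ab}=0$. As $\nabla V_a$ is skew-symmetric, it follows that $|\nabla V_a|^2\geq2\sum_b|\nabla_{V_b}V_a|^2$. Hence $\Delta\phi\geq-\sum_a\Ric(V_a,V_a)\geq k\lambda$.

\textbf{Step 3.} The function $\phi_m=\max\{\phi,-m\}$ is locally constant near $\{w=0\}$. By Kato's inequality, $\Delta\phi_m\geq k\lambda\,1_{\{\phi>-m\}}$ weakly on $\B_9$. The weak Harnack inequality (\cite{GT}, Theorem 8.18), applied to $\sup_{\B_9}\phi_m-\phi_m$, and (\ref{wbounds}) give $\|\phi_m\|_{L^q(\B_4)}\leq C$ for all $m\geq0$. Letting $m\to\infty$, we obtain the $L^q$ bound. In particular $w>0$ almost everywhere on $\B_4$, and the last assertion follows as well.
\end{proof}

\subsection{Lattices}\label{lattices}

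Let $\Lambda$ be a lattice of rank between $1$ and $n$ in a Euclidean space, and let $s_1\leq s_2\leq\dots$ be the logarithms of its successive minima. They play the role of the spectrum of norms in \cite{SZ}. Let $\Lambda(s)$ be the subgroup generated by the vectors of norm at most $e^s$. Its rank is $k(s)=|\{j\mid s_j\leq s\}|$, and Minkowski's second theorem gives
\begin{equation}\label{minkowski}
\big|\log\covol\Lambda(s)-(s_1+\dots+s_{k(s)})\big|\leq C\qquad\text{for }s\geq s_1.
\end{equation}
The intersection of $\Lambda$ with the span of $\Lambda(s_k)$ is generated by vectors of norm at most $ne^{s_k}$. Hence
\begin{equation}\label{gap}
\Lambda(s)\text{ is constant for }s_k+\log n\leq s<s_{k+1},
\end{equation}
where $s_{k+1}=\infty$ if $k$ is the rank of $\Lambda$. For $y>0$, let $s(y)>s_1$ be the unique solution of
\begin{equation}\label{level}
\sum_j\max\{s-s_j,0\}=y.
\end{equation}
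The left side has slope between $1$ and $n$ for $s>s_1$.

\section{Local potentials}\label{local}

In this section we attach to each thin chart a function that is almost strictly subharmonic and almost independent of the chart. Building such functions from covolumes of sublattices goes back to Eskin--Margulis--Mozes \cite{EMM}.

\begin{thm}\label{potentials}
For each $\delta\in(0,1]$ there are $t_0\in(0,1)$ and $S>0$, depending only on $n,\lambda,\delta$, such that one can assign to each chart $\iota$ with $t(\iota)\leq t_0$ a function $\Phi_\iota\in L^1(\B_4)$ and a number $\ell_\iota$ with the following properties.
\begin{enumerate}
\item[(a)] $|\ell_\iota-\log t(\iota)|\leq S$ and $\|\Phi_\iota-\ell_\iota\|_{L^1(\B_4)}\leq C$.
\item[(b)] For all non-negative $\psi\in C_c^2(\B_1)$,
\[ \int\Phi_\iota\,\Delta\psi\,d\vol_g\geq\lambda\int\psi\,d\vol_g-\delta\|\psi\|_{C^2}. \]
\item[(c)] If also $t(\iota')\leq t_0$ and $\tau\in\mathcal{T}(\iota,\iota')$, then $\|\Phi_{\iota'}\circ\tau-\Phi_\iota\|_{L^1(\B_1)}\leq\delta$.
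\end{enumerate}
\end{thm}

We first identify the limits of the local groups. The \textit{data} of a chart $\iota$ are its metric $g\in\mathcal{M}$ and the finite set
\[ \{(h-\id)/t(\iota)\mid h\in G(\iota)\}\subset\mathcal{V}. \]
We give the closed subsets of $\mathcal{V}$ the Chabauty topology, so the data lie in a compact metrizable space. A \textit{model} is a limit $(g,\Lambda)$ of the data of charts $\iota_i$ with $t(\iota_i)\to0$, where $M$ and $\Gamma$ may vary with $i$. The set of models is compact, and their metrics satisfy $\Ric\leq-\lambda$.

\begin{lem}\label{model}
If $(g,\Lambda)$ is a model, then $\Lambda$ is a lattice in a $g$-abelian space, and its shortest non-zero vector has norm $1$.
\end{lem}

\begin{proof}
Write $t_i=t(\iota_i)$. Clearly $\Lambda$ contains a vector of norm $1$, and no non-zero vector of smaller norm. Let $V,W\in\Lambda$, and choose $h_i,k_i\in G(\iota_i)$ with
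\[ h_i=\id+t_iV_i,\quad k_i=\id+t_iW_i,\quad V_i\to V,\quad W_i\to W\ \text{ in }C^2(\overline{\B}_9). \]
The components of $V$ are harmonic by Lemma \ref{displacement}. Dividing $h_i^*g_i-g_i=0$ by $t_i$ and using $g_i\to g$ in $C^1$, we see that $V$ is a Killing field.

On compact subsets of $\B_9$ we have $(h_ik_i-\id)/t_i\to V+W$ and $(h_i^{-1}-\id)/t_i\to-V$. By Lemma \ref{displacement}, the convergence holds in $\mathcal{V}$. So $\Lambda$ is a group.

Next we use the commutator argument of Bieberbach and Zassenhaus. On compact subsets of $\B_9$,
\begin{equation}\label{commutator}
h_ik_i-k_ih_i=t_i(V_i\circ k_i-V_i)-t_i(W_i\circ h_i-W_i)=O(t_i^2).
\end{equation}
So for large $i$ the commutator of $h_i$ and $k_i$ has norm less than $t_i$, and is therefore trivial. Dividing (\ref{commutator}) by $t_i^2$ gives $[V,W]=0$.

Since $\mathcal{V}$ is a closed cone containing the group $\Lambda$, it contains the real span of $\Lambda$. This span is thus $g$-abelian, and its dimension is at most $n$ by Proposition \ref{bochner}.
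\end{proof}

\begin{proof}[Proof of Theorem \ref{potentials}:]
Let $S\geq1$, to be chosen below. Let $g\in\mathcal{M}$ satisfy $\Ric\leq-\lambda$, and let $\Lambda\neq0$ be a lattice in a $g$-abelian space. With the notation of Section \ref{lattices}, set
\[ \Phi^y:=\frac{y+\phi_{\Lambda(s(y))}}{k(s(y))},\qquad\Phi_{g,\Lambda}:=\frac1S\int_0^S\Phi^y\,dy,\qquad\ell_\Lambda:=\frac1S\int_0^Ss(y)\,dy. \]
Replacing $\Lambda$ by $\rho\Lambda$ with $\rho>0$ adds $\log\rho$ to $s(y)$ and to $\Phi^y$. By (\ref{level}), $y=ks(y)-(s_1+\dots+s_k)$ with $k=k(s(y))$. So (\ref{minkowski}) and Proposition \ref{bochner} give
\begin{equation}\label{phiy}
\|\Phi^y-s(y)\|_{L^q(\B_4)}\leq C,\qquad\int\Phi^y\Delta\psi\,d\vol_g\geq\lambda\int\psi\,d\vol_g
\end{equation}
for non-negative $\psi\in C_c^2(\B_1)$. For a model we have $s_1=0$, so $0\leq s(y)\leq y$.

\begin{center}
\textbf{Claim 1:} The map $(g,\Lambda)\mapsto\Phi_{g,\Lambda}\in L^1(\B_4)$ is continuous on the set of models.
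\end{center}

Let $(g_i,\Lambda_i)\to(g,\Lambda)$, and let $\sigma_i\to\sigma$, where $e^\sigma$ is not the norm of a vector of $\Lambda$. Non-zero vectors of all these lattices have norm at least $1$. So for large $i$ the vectors of $\Lambda_i$ of norm at most $e^{\sigma_i}$ correspond bijectively to those of $\Lambda$ of norm at most $e^\sigma$, and any given integer relation in $\Lambda$ holds for the approximating vectors. It follows that $\Lambda_i(\sigma_i)$ has a basis converging to a basis of $\Lambda(\sigma)$.

In particular, the level $s(y)$ of $\Lambda_i$ converges to that of $\Lambda$. For all but countably many $y$, the corresponding functions $e^{\phi}$ then converge uniformly to a function that is positive almost everywhere on $\B_4$. The $L^q$ bound in (\ref{phiy}) upgrades this to convergence of the functions $\Phi^y$ in $L^1(\B_4)$. Claim 1 follows by dominated convergence in $y$.

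Now consider charts $\iota_i,\iota_i'$ with $t(\iota_i)\to0$, and transitions $\tau_i\in\mathcal{T}(\iota_i,\iota_i')$. By Lemma \ref{counting}(c), after passing to a subsequence, $t(\iota'_i)/t(\iota_i)\to\rho\in[1/C,C]$, the data converge to models $(g,\Lambda)$ and $(g',\Lambda')$, and $\tau_i$ converges in $C^1$ to a local isometry $\tau$ from $g$ to $g'$.

\begin{center}
\textbf{Claim 2:} $\|\Phi_{g',\Lambda'}\circ\tau+\log\rho-\Phi_{g,\Lambda}\|_{L^1(\B_1)}\leq C_1/S$, where $C_1=C_1(n)$.
\end{center}

Put $\widehat\Lambda=\rho\Lambda'$, and mark with a hat the objects associated to $(g',\widehat\Lambda)$. Suppose $h_i\in G(\iota_i)$ and $(h_i-\id)/t(\iota_i)\to V$, and let $h_i'=\tau_ih_i\tau_i^{-1}$. By Lemma \ref{counting}(c), the fields $(h_i'-\id)/t(\iota_i)$ subconverge to some $JV\in\widehat\Lambda$. The identity $h'_i\tau_i=\tau_ih_i$ gives
\[ (JV)\circ\tau=d\tau(V)\quad\text{on }\B_5. \]
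This determines $JV$, since $\tau(\B_5)\supset\B_1$. Applying the same argument to $\tau_i^{-1}$, we see that $J:\Lambda\to\widehat\Lambda$ is an isomorphism that changes norms by a factor at most $e^b$, where $b=b(n)$.

Consequently $|s_j-\widehat s_j|\leq b$ for all $j$, and $|s(y)-\widehat s(y)|\leq b$ for all $y$. By (\ref{phiy}),
\begin{equation}\label{crude}
\|\widehat\Phi^y\circ\tau-\Phi^y\|_{L^1(\B_1)}\leq C\qquad\text{for all }y.
\end{equation}
Suppose that $s=s(y)$ lies in a gap, meaning that its distance from every $s_j$ exceeds $2b+\log n$. Then $\Lambda(s-2b)=\Lambda(s+2b)$ by (\ref{gap}), while
\[ J\Lambda(s-2b)\subset\widehat\Lambda(\widehat s(y))\subset J\Lambda(s+2b). \]
So $\widehat\Lambda(\widehat s(y))=J\Lambda(s)$, and as $\tau$ is an isometry, $\widehat\Phi^y\circ\tau=\Phi^y$ on $\B_1$. The remaining values of $y$ form a set of measure at most $2n^2(2b+\log n)$. Using (\ref{crude}) on this set proves Claim 2.

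Take $S=\max\{1,2C_1/\delta\}$. For each chart $\iota$, choose a model $(g_\iota,\Lambda_\iota)$ nearest to its data. By compactness, the distance between the two tends to $0$ uniformly as $t(\iota)\to0$. (If there are no models, then $t(\iota)$ is bounded below and there is nothing to prove.) Define
\[ \Phi_\iota:=\log t(\iota)+\Phi_{g_\iota,\Lambda_\iota},\qquad\ell_\iota:=\log t(\iota)+\ell_{\Lambda_\iota}. \]
Property (a) follows from (\ref{phiy}).

In (b), the constant $\log t(\iota)$ contributes nothing, and the rest satisfies the inequality without error for the metric $g_\iota$. Both Laplacians have the form $g^{ij}\partial_i\partial_j$, so passing from $g_\iota$ to $g$ costs at most $CS\|g-g_\iota\|_{C^0}\|\psi\|_{C^2}$. This is at most $\delta\|\psi\|_{C^2}$ if $t_0$ is small.

If (c) failed for every $t_0$, we would get sequences $\iota_i,\iota_i',\tau_i$ as above violating it. The chosen models converge to $(g,\Lambda)$ and $(g',\Lambda')$. By Claims 1 and 2, the norm in (c) converges to a limit that is at most $\delta/2$, a contradiction.
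\end{proof}

\section{Volume of the thin part}\label{global}

The goal of this section is the following estimate.

\begin{thm}\label{main}
If $X$ has finite volume, then for all $r\in(0,1]$ and $\varepsilon>0$,
\[ \vol(X_{<\varepsilon})\leq C(n,\lambda,r)\,\varepsilon^{c\lambda r^2}\vol(X)+\frac{C}{\lambda r^2}\vol(\Sigma_r). \]
\end{thm}

We begin with a construction that does not require finite volume. Choose a maximal $1/2$-separated set $\{x_a\}$ in $X\setminus\Sigma_1$, and a chart $\iota_a$ at a lift of each $x_a$. We write $N_a,t_a,P_a,\Phi_a,\ell_a$ for the objects associated to $\iota_a$, and $U_a=\pi\iota_a(\B_1)$. Two indices, possibly equal, are \textit{neighbors} if $U_a\cap U_b\neq\emptyset$. If $b$ is a neighbor of $a$, then $x_b$ lifts to $\B_3$ in the chart $\iota_a$. So each index has at most $C$ neighbors, and by Lemma \ref{counting},
\begin{equation}\label{neighbors}
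\sum_bN_b^{-1}|\mathcal{T}(\iota_a,\iota_b)|\leq C,\qquad|\log t_a-\log t_b|\leq L=L(n)\ \text{ for neighbors }a,b.
\end{equation}

Fix $\beta\in C_c^\infty(\B_1)$ with $0\leq\beta\leq1$ and $\beta=1$ on $\B_{9/10}$, and let $F=\sum_aN_a^{-1}P_a\beta$. By (\ref{neighbors}), $\|F\circ\iota_a\|_{C^2(\B_1)}\leq C$. By the second part of Lemma \ref{counting}(a), $N_a^{-1}P_a\beta\geq c_0=c_0(n)$ on $B_{x_a}(1/2,X)$, so $F\geq c_0$ outside $\Sigma_1$. Take a smooth function $\chi\geq c_0/2$ with $\chi(s)=s$ for $s\geq c_0$, and put $\psi_a=\beta/\chi(F\circ\iota_a)$. Then
\begin{equation}\label{partition}
\|\psi_a\|_{C^2}\leq C,\qquad\int\psi_a\geq c,\qquad\sum_aN_a^{-1}P_a\psi_a=1\ \text{ on }X\setminus\Sigma_1.
\end{equation}
Here and below, integrals in a chart are taken with respect to its metric. For a set $D$ of indices, define its \textit{weight} by $\omega(D)=\sum_{a\in D}N_a^{-1}$. Integrating $\sum_{a\in D}N_a^{-1}P_a\beta\leq C$ gives
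\begin{equation}\label{weight}
\omega(D)\leq C\vol\Big(\bigcup_{a\in D}U_a\Big).
\end{equation}

Apply Theorem \ref{potentials} with $\delta=c\lambda$, where $c$ is small enough for (\ref{lower}) and (\ref{drift}) below, and define
\[ \Phi:=\sum_{a\,:\,t_a\leq t_0}N_a^{-1}P_a(\psi_a\Phi_a)\in L^1_{loc}(X). \]
Call an index $a$ \textit{good} if $U_a\cap\Sigma_1=\emptyset$ and $t_b\leq t_0$ for all neighbors $b$ of $a$. For such $a$, on $\B_1$ we have
\[ \Phi\circ\iota_a-\Phi_a=\sum_bN_b^{-1}\sum_{\tau\in\mathcal{T}(\iota_a,\iota_b)}(\psi_b\circ\tau)(\Phi_b\circ\tau-\Phi_a). \]
By (\ref{neighbors}) and Theorem \ref{potentials}(c), this has norm at most $C\delta$ in $L^1(\B_1)$. So for good $a$ and non-negative $\psi\in C_c^2(\B_1)$,
\begin{gather}
\|\Phi\circ\iota_a-\ell_a\|_{L^1(\B_1)}\leq C,\label{osc}\\
\int(\Phi\circ\iota_a)\Delta\psi\geq\lambda\int\psi-C\delta\|\psi\|_{C^2}.\label{sub}
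\end{gather}

Let $\partial D$ be the set of indices that have a neighbor in $D$ and a neighbor outside $D$.

\begin{lem}\label{iso}
Assume $X$ has finite volume. If all neighbors of all elements of $D$ are good, then $\lambda\,\omega(D)\leq C\,\omega(\partial D)$.
\end{lem}

\begin{proof}
The total weight is finite by (\ref{weight}), and each index has finitely many neighbors. By exhaustion and dominated convergence, we may assume $D$ is finite. Let $m=\sum_{a\in D}N_a^{-1}P_a\psi_a$. It has compact support disjoint from $\Sigma_1$, and $\|m\circ\iota_b\|_{C^2(\B_1)}\leq C$ for all $b$. By (\ref{partition}), (\ref{sub}) and the choice of $\delta$,
\begin{equation}\label{lower}
\int_X\Phi\,\Delta m=\sum_{a\in D}N_a^{-1}\int(\Phi\circ\iota_a)\Delta\psi_a\geq c\lambda\,\omega(D).
\end{equation}
On the other hand, $\nabla m=\sum_bN_b^{-1}(P_b\psi_b)\nabla m$ by (\ref{partition}), so
\[ \int_X\Phi\,\Delta m=\sum_bN_b^{-1}\int(\Phi\circ\iota_b)\dive\big(\psi_b\nabla(m\circ\iota_b)\big). \]
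If $b\notin\partial D$, then $m\circ\iota_b$ is identically $0$ or identically $1$ on $\B_1$, and the corresponding term vanishes. If $b\in\partial D$, then $b$ is good. The divergence is bounded by $C$ and has integral zero, so we may subtract $\ell_b$ from $\Phi\circ\iota_b$. By (\ref{osc}), the term is at most $CN_b^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}:]
Multiplying distances by $2/r$ preserves the lower Ricci bound and replaces $\lambda$ by $\lambda r^2/4$. It turns $\Sigma_r$ into $\Sigma_2$, and $\varepsilon$-thin points become $(2/r)^n\varepsilon$-thin. It is therefore enough to prove
\begin{equation}\label{unit}
\vol(X_{<\varepsilon})\leq C(n,\lambda)\,\varepsilon^{c\lambda}\vol(X)+C\lambda^{-1}\vol(\Sigma_2).
\end{equation}

Let $D_s$ be the set of indices $a$ such that $t_a\leq e^{-s}$ and $U_b\cap\Sigma_1=\emptyset$ for all neighbors $b$ of $a$. For $s\geq s_0:=2L-\log t_0$, the set $D_s$ satisfies the hypothesis of Lemma \ref{iso}. Let $Z$ be the set of indices with $U_a\subset\Sigma_2$, so that $\omega(Z)\leq C\vol(\Sigma_2)$ by (\ref{weight}).

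\begin{center}
\textbf{Claim:} $\partial D_s\subset(D_{s-L}\setminus D_{s+L})\cup Z$.
\end{center}

Let $a\in\partial D_s\setminus Z$. Then $U_a$ contains a $2$-regular point, so $U_b\cap\Sigma_1=\emptyset$ for every $b$ within two steps of $a$. Hence $a$ has a neighbor with $t_b\leq e^{-s}$ and another with $t_b>e^{-s}$. The claim follows from (\ref{neighbors}).

Set $f(s)=\omega(D_s)$. This function is non-increasing and at most $C\vol(X)$. By Lemma \ref{iso} and the claim, there is $C_2=C_2(n)$ such that for $s\geq s_0$,
\[ \lambda f(s+L)\leq C_2\big(f(s-L)-f(s+L)+\vol(\Sigma_2)\big). \]
Equivalently, $f(s+L)\leq\theta\,(f(s-L)+\vol(\Sigma_2))$ with $\theta=C_2/(C_2+\lambda)\leq e^{-c\lambda}$. Iterating, we get for all $s$
\[ f(s)\leq C(n,\lambda)e^{-c\lambda s}\vol(X)+C_2\lambda^{-1}\vol(\Sigma_2). \]

Let $x\in X_{<\varepsilon}\setminus\Sigma_2$. By Lemma \ref{counting}(b), every $a$ with $x\in U_a$ belongs to $D_s$, where $s=-\frac{\log\varepsilon}{n(n+1)}-C$. So $\sum_{a\in D_s}N_a^{-1}P_a\psi_a=1$ at $x$. Integrating gives $\vol(X_{<\varepsilon}\setminus\Sigma_2)\leq Cf(s)$, and (\ref{unit}) follows.
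\end{proof}

\section{Lower sectional curvature bounds}\label{thick}

Here we prove Theorem \ref{sec-thm}. To allow infinite volume, we test $\Phi$ against the heat kernel.

\begin{thm}\label{point}
If $\Sigma_1=\emptyset$, then there is $x\in X$ with $\vol B_x(1,X)\geq\varepsilon(n,\lambda)>0$.
\end{thm}

\begin{proof}
Suppose $X=X_{<\varepsilon}$. If $\varepsilon$ is small enough in terms of $n$ and $\lambda$, Lemma \ref{counting}(b) gives $t_a\leq t_0$ for all $a$, so every index is good. Fix $x\in M$. By Theorem \ref{potentials}(a) we have $\ell_a\leq S$. Applying (\ref{neighbors}) along chains of neighbors, we also see that $|\ell_a|$ grows at most linearly in $d(\pi x,x_a)$.

Let $p_s(y)=\sum_{\gamma\in\Gamma}p^M_s(x,\gamma y)$, where $p^M_s$ is the heat kernel of $M$. This is a positive $\Gamma$-invariant solution of the heat equation. By stochastic completeness and the Gaussian bounds of \cite{LY}, $\int_Xp_s=1$, and $\int_Xp_s\,d(\pi x,\cdot)$ is locally bounded in $s$. The parabolic Schauder and Harnack estimates in the charts give
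\[ \|p_s\circ\iota_a\|_{C^2(\B_1)}\leq C\inf_{\B_1}p_{s+1}\circ\iota_a\qquad\text{for }s\geq1. \]
Together with (\ref{partition}), this yields
\begin{equation}\label{heat}
\sum_aN_a^{-1}\|p_s\circ\iota_a\|_{C^2(\B_1)}\leq C\int_Xp_{s+1}=C.
\end{equation}
The same sum with the additional factors $1+|\ell_a|$ is locally bounded in $s\geq1$. In view of (\ref{osc}), this justifies the interchanges of sums and integrals below.

Let $u(s)=\int_X\Phi\,p_s$. Writing $\Phi\circ\iota_a=\ell_a+(\Phi\circ\iota_a-\ell_a)$ and using (\ref{osc}) and (\ref{heat}),
\[ u(s)=\sum_aN_a^{-1}\int\psi_a\,(\Phi\circ\iota_a)(p_s\circ\iota_a)\leq S+C\qquad\text{for }s\geq1. \]
On the other hand, $p_s=\sum_aN_a^{-1}P_a(\psi_a\cdot p_s\circ\iota_a)$. So by (\ref{sub}), (\ref{heat}) and the choice of $\delta$,
\begin{equation}\label{drift}
\int_X\Phi\,\Delta p_s=\sum_aN_a^{-1}\int(\Phi\circ\iota_a)\,\Delta(\psi_a\cdot p_s\circ\iota_a)\geq\lambda-C\delta\geq\frac\lambda2.
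\end{equation}
Integrating in time, $u(s)\geq u(1)+\lambda(s-1)/2$, which contradicts the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sec-thm}:]
The hypotheses give $-1\leq\sec\leq n-2$ and $\Ric\geq-(n-1)$. By Theorem \ref{jk}, $\Sigma_r=\emptyset$ for some $r=r(n)\leq1$. The first assertion is Theorem \ref{point} applied to $r^{-1}M$, and the second is Theorem \ref{main}.
\end{proof}

\section{Non-collapsed covers and Einstein manifolds}\label{singular}

By Theorem \ref{main}, it remains to show that $\vol(\Sigma_r)/\vol(X)=o(r^2)$, uniformly in each of the two classes. Let $f\geq0$ be a function on $X$, and let $s\leq1$. Unfolding over $\Gamma$ gives
\[ \int_X\Big(\fint_{B_x(s,M)}f\Big)dx=\int_Xf(y)\Big(\int_{B_y(s,M)}\frac{dx}{\vol B_x(s,M)}\Big)dy. \]
By the Bishop--Gromov inequality, it follows that
\begin{equation}\label{average}
c\int_Xf\leq\int_X\Big(\fint_{B_x(s,M)}f\Big)dx\leq C\int_Xf.
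\end{equation}

\begin{proof}[Proof of Theorem \ref{ric-thm}:]
Fix $x\in M$, and let $y$ be a lift of $x$ to the universal cover $Y$ of $B_x(1,M)$. Let $R\subset B_x(1,M)$ be the set of points that are not $r$-regular in $M$, and $\widehat R\subset Y$ its preimage. A chart of $Y$ projects to a chart of $M$, so no point of $\widehat R$ is $r$-regular in $Y$.

Put $s=1/30$, and let $\nu$ be the number of deck transformations of $Y$ that move $y$ by less than $2s$. Each point of $B_x(s,M)$ has at least $\nu$ lifts in $B_y(3s,Y)$, and at most $\nu$ lifts in $B_y(s,Y)$. By Theorem \ref{cn} and the Bishop--Gromov inequality,
\[ \frac{\vol(R\cap B_x(s,M))}{\vol B_x(s,M)}\leq\frac{\vol(\widehat R\cap B_y(3s,Y))}{\vol B_y(s,Y)}\leq C(n,v)r^3. \]
Applying (\ref{average}) to the indicator function of $\Sigma_r$, we get $\vol(\Sigma_r)\leq C(n,v)r^3\vol(X)$.

In Theorem \ref{main}, first choose $r$ so that the second term is at most $\eta\vol(X)/2$, and then $\varepsilon$ so that the first one is too. For $\eta=1/2$, this shows that some unit ball of $X$ has volume at least $\varepsilon(n,\lambda,v)$.
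\end{proof}

\begin{proof}[Proof of Corollary \ref{hurwitz}:]
The group $\Gamma=\Iso(M)$ is finite by Bochner's theorem, and $\vol(M/\Gamma)=\vol(M)/|\Gamma|$. Apply Theorem \ref{ric-thm} or Theorem \ref{sec-thm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{einstein}:]
We may take $\lambda=1$. By Theorems \ref{anderson} and \ref{jk}, there is $c_1=c_1(n)$ such that for $s\leq1$, every point of $\Sigma_{c_1s}$ satisfies $s^n\fint_{B_x(s,M)}|\Rm|^{n/2}>c$. Markov's inequality and (\ref{average}) give
\[ \vol(\Sigma_{c_1s})\leq Cs^n\int_X|\Rm|^{n/2}\leq CEs^n\vol(X). \]
Since $n\geq3$, we conclude as in the proof of Theorem \ref{ric-thm}.
\end{proof}

\end{document}
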